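# Independent Spanning Trees in Highly Connected Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spanning trees with a common root are *independent* if the paths they provide from each vertex to the root are internally disjoint. Zehavi and Itai conjectured in 1989 that every $k$-connected graph has $k$ independent spanning trees at every root. This is known for $k\le 4$, and the best general bound is $\Omega(k/\log^2 n)$ trees in an $n$-vertex graph. These results leave open whether any constant connectivity forces five trees. We prove the qualitative form of the conjecture: there is a function $f(t)=2^{2^{O(t)}}$ such that every $f(t)$-connected graph has $t$ independent spanning trees at every root. The proof assigns coordinates in an ordered group to the vertices, and constructs them through a density argument on overlapping vertex sets.

## 1 Introduction

Let $G$ be a finite simple graph with a root $r$. Spanning trees $T_1,\dots,T_t$ are *independent* if, for every $v\ne r$, their $v$–$r$ paths are distinct and internally vertex-disjoint. Itai and Rodeh [IR88] introduced such trees for reliable broadcast: a message sent along all of them survives any $t-1$ failures of intermediate vertices. Zehavi and Itai [ZI89] conjectured that $k$-connectivity guarantees $k$ independent spanning trees. In other words, the paths given by Menger's theorem can be chosen consistently for all vertices at once.

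**Prior work on exact bounds.** The conjecture holds for $k=2$ [IR88], $k=3$ [CM88, ZI89] and $k=4$ [CLY06], and for planar graphs [Huc99a]. Its directed analogue is false [Huc95], but holds for acyclic digraphs [Huc99b]. For $k\ge5$, the conjecture has recently been used as a hypothesis in work on local certification [CLT26].

**Prior work on approximate bounds.** Approximate and exact versions are known for random and pseudorandom graphs [HLM+25, DFK+25]. For general graphs, Censor-Hillel, Ghaffari, Giakkoupis, Haeupler and Kuhn [CGG+17] obtain $\Omega(k/\log^2 n)$ trees from disjoint connected dominating sets. That approach must lose a factor depending on $n$, since some $k$-connected graphs have only $O(k/\log n)$ such sets [CGK14]. To our knowledge, no connectivity independent of $n$ was known to force five independent spanning trees.

### 1.1 Our Results

**Theorem 1.** *Let $t\ge2$ and $f(t)=(10^{20}4^t)^{17^{t+1}}$. Every $f(t)$-connected graph has $t$ independent spanning trees rooted at any prescribed vertex.*

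Thus every $k$-connected graph has $\Omega(\log\log k)$ independent spanning trees, whatever its order. We have not optimized $f$. The bound of [CGG+17] is stronger when $k$ is much larger than $\log^2 n$, and we do not decide the exact conjecture.

### 1.2 Technical Background and Overview

We give each vertex $t$ coordinates, so that it has a neighbor in each of $t$ sectors around it. Following sector $i$ gives the $i$-th tree. This extends the use of $st$-numberings for two trees [IR88] and of Schnyder's coordinates for three [Sch89]. Joining two parts that depend on each other leads us to take the coordinates in a nonabelian ordered group.

The basic reduction removes a vertex and later places it far away in direction $i$. Its neighbors lose an edge, but obtain sector $i$ for free. This is a gain for a neighbor that did not already have sector $i$, which can happen only $t$ times. The difficulty is to prevent other losses from accumulating.

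For this we define a recursive class of vertex sets called *blocks*. Section 3 shows that every highly connected graph is a block, using Mader's minimal dense subgraphs [Mad72] and a count of overlapping pieces in the style of Lovász and Yemini [LY82]. Section 4 shows that blocks survive gainful removals. It also shows that if no removal is affordable, then smaller blocks can be merged, a dichotomy modeled on Mader's contraction argument [Mad67]. Section 5 constructs coordinates for every block.

## 2 Preliminaries

Fix $t\ge 2$ and a graph $H$. The elements of $[t]$ are *colors*. A *tagging* gives each vertex $v$ a set $F(v)\subseteq[t]$. For a coloring $c$ of some vertices, the tagging $F^c$ adds $c(z)$ to the tags of every neighbor of $z$. The *level* of $A\subseteq[t]$ is $\ell(A)=\max([t]\setminus A)$, with $\ell([t])=0$. Write $\ell(v)=\ell(F(v))$.

A *link* between vertex sets $A,B$ is a common vertex or an edge between $A\setminus B$ and $B\setminus A$. Let $\kappa(A,B)$ be the maximum number of disjoint links. It is monotone and subadditive in each argument.

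### 2.1 Placements

All group orders are total and invariant on both sides. Products are ordered lexicographically. For $p,q\in\Gamma^t$, the point $q$ is in *sector $i$* of $p$ if $q_ip_i^{-1}>q_jp_j^{-1}$ for all $j\ne i$.

A *placement* of $X$ is a map $x:X\to\Gamma^t$. An *extension* is a placement of a superset, possibly in another group, that preserves all sector relations. A *refinement* appends coordinates, passing to $\Gamma\times\Gamma'$.

A set $U$ is *solvable over $X$* if every placement of $X$ has an extension to $X\cup U$ in which each $v\in U\setminus X$ has a neighbor in sector $i$ for every $i\notin F(v)$.

**Lemma 1.** *Let $H=G-r$. Tag $t$ distinct neighbors of $r$ with $1,\dots,t$ respectively, and use no other tags. If $V(H)$ is solvable over $\emptyset$, then $G$ has $t$ independent spanning trees rooted at $r$.*

*Proof.* In $T_i$, let the parent of $v$ be $r$ if $i\in F(v)$, and a neighbor in sector $i$ otherwise. Within $H$, the value $x_j(v)^{-1}x_i(v)$ strictly increases along $T_i$ and strictly decreases along $T_j$. Hence there are no cycles, and two paths from $v$ meet only at $v$ and $r$. They end with different edges. ∎

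The next lemma is assignment duality for ordered groups. We prove it in Appendix A.

**Lemma 2.** *Take a placement, a set $\emptyset\ne J\subseteq[t]$, and $|J|$ designated placed vertices. After a refinement there is $p\in\Gamma^J$ such that, for each placed $y$, a unique $c(y)\in J$ maximizes $x_j(y)p_j^{-1}$, and $c$ is bijective on the designated vertices.*

A placement is *$s$-layered* if its group is $\mathbb R\times\Gamma$ and each placed vertex is low or high. *Low* means that all $t$ real parts are zero. *High* means that the real part of coordinate $s$ exceeds all the others. A high point is in sector $s$ of every low point. Prepending zeros makes any placement layered.

**Lemma 3.** *In an $s$-layered placement, the point $p$ of Lemma 2 extends to all coordinates so that every placed $y$ is in sector $c(y)$ of $p$. Moreover:*

1. *If $s\notin J$, then $p$ can be high and in sector $s$ of every placed vertex.*
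2. *If $s\in J$ and the designated vertices are high, then $p$ can be high. When $J=\{s\}$, this choice guarantees the stated sector only for high $y$.*

*Proof.* For the first assertion and (1), give the coordinates outside $J$ a large real part $L$, except that coordinate $s$ gets $2L$ if $s\notin J$.

For (2), consider real parts. If $y$ is designated and $c(y)=j\ne s$, then $p_s-p_j\ge x_s(y)-x_j(y)>0$. Set $p_k=p_s-\delta$ for $k\notin J$, with $\delta>0$ small. Then, as seen from $p$, coordinate $s$ beats $k$ at every high vertex, and every $j\in J\setminus\{s\}$ beats $k$ at every low vertex. ∎

We *insert* a separately placed set $Y$ at $p$ by giving $v\in Y$ the coordinates $(p_i,x_i(v))$ and each old vertex $y$ the coordinates $(x_i(y),1)$. The relations inside $Y$ persist, and $y$ is in sector $c(y)$ of every vertex of $Y$.

**Lemma 4.** *Let $X,O,Y$ be disjoint, separately placed sets. Let $I,J$ be disjoint color sets with $i_0\in I$. Let $c:O\to I$ and, if $J\neq\emptyset$, $d:Y\to J$ come from Lemma 2. There is a common extension in which:*

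- *each $z\in O$ is in sector $c(z)$ of every vertex of $Y$;*
- *each $y\in Y$ is in sector $d(y)$ of every vertex of $O$;*
- *$X$ is in sector $i_0$ of every vertex of $Y$;*
- *if a color $j_0\notin I\cup J$ is specified, $X$ is in sector $j_0$ of every vertex of $O$.*

*Proof.* Embed the three groups in their product $\Gamma$. Let $p$ and $q$ define $c$ and $d$. The wreath product $\Gamma\wr\mathbb Z$ consists of elements $a\sigma^n$, where $a:\mathbb Z\to\Gamma$ is finitely supported and conjugation by $\sigma$ shifts indices up. Order it first by $n$, and then lexicographically from the least index. This order is invariant on both sides. Identify $\Gamma$ with index $0$.

Put $\alpha_{i_0}=-1$, $\alpha_j=2$ for $j\in J$, and $\alpha_k=0$ otherwise. Put $\rho_i=p_i^{-1}\sigma^2$ for $i\in I$, $\rho_j=\sigma^{-2}q_j$ for $j\in J$, $\rho_{j_0}=\sigma^{-1}$, and $\rho_k=1$ otherwise. Multiply coordinate $k$ on the right by $\sigma^{\alpha_k}$ on $Y$, and by $\rho_k\sigma^{\alpha_k}$ on $O$. Relations within each set are unchanged.

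The ratio from $y\in Y$ to $z\in O$ is $x_k(z)\rho_kx_k(y)^{-1}$. Its exponent of $\sigma$ is largest exactly for $k\in I$, and there the entry $x_k(z)p_k^{-1}$ at index $0$ decides the comparison. The reverse ratio behaves in the same way on $J$. Finally, the exponent is uniquely smallest at $i_0$ on $Y$ and at $j_0$ on $O$, which gives the claims about $X$. ∎

### 2.2 Constants

Let $M=10^{20}4^t$ and $w_0=M$, and define
$$u_\ell=3w_\ell,\quad g_\ell=Mw_\ell,\quad \theta_\ell=Mg_\ell^2,\quad h_\ell=M\theta_\ell^2,\quad \beta_\ell=\theta_\ell h_\ell,\quad w_{\ell+1}=M\beta_\ell .$$
Then $w_{\ell+1}\le w_\ell^{17}$, so $8\beta_t+1\le f(t)$. When a rank $s$ is fixed, we omit the subscript $s$. The numerical inequalities below follow from these large separations.

## 3 Blocks and Systems

We define blocks in Section 3.1 and prove two counting lemmas in Section 3.2. In Section 3.3 we build blocks by merging.

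### 3.1 Definitions

A *block* $B$ is a vertex set with a *type* $T(B)\subseteq[t]$ and a derivation by the rules below. It *lacks* the colors in $J(B)=[t]\setminus T(B)$. It is *complete* if it lacks none, and *deficient* otherwise. Put $m(B)=|J(B)|$, $\ell(B)=\ell(T(B))$, and
$$\operatorname{cap}(B)=4^{m(B)}u_{\ell(B)},\qquad \tau(B,v)=w_{\max(\ell(B),\ell(v))}+2\operatorname{cap}(B),$$
$$\tau(A,B)=w_{\max(\ell(A),\ell(B))}+2\cdot4^{|J(A)\cap J(B)|}\,u_{\min(\ell(A),\ell(B))}.$$

- **(R1)** If $\kappa(A,B)\ge\tau(A,B)$, then $A\cup B$ is a block of type $T(A)\cup T(B)$.
- **(R2)** If $v\notin B$ has at least $\tau(B,v)$ neighbors in $B$, then $B+v$ is a block of type $T(B)$.
- **(R3)** If $j\in J(B)$ tags at least $w_{\ell(B)}+2\operatorname{cap}(B)$ vertices of $B$, then $j$ may be added to its type.
- **(R4)** The vertex set of a frame, defined below, is a block.

The thresholds do not increase when types grow. They are at most $g_s$ when all levels are at most $s$. Also, $\tau(A,B)\le2w_{\ell(B)}$ when $\ell(A)<\ell(B)$.

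A *system* $S$ of *rank* $s$ has a vertex set $V$, a family $\mathcal B$ of blocks in $V$ called *bodies*, a set $E\subseteq E(H[V])$ of *counted edges*, and *marks* $\varphi(v)\subseteq F(v)$. We require:

- Bodies have level at most $s$, and no counted edge lies inside a body.
- A vertex with $\ell(\varphi(v))>s$ meets at most one counted edge.
- A color that a body lacks marks fewer than $g$ of its vertices.

Systems also carry *tokens*, which record past losses. Each mark $(v,j)$ owns at most $10tg$ tokens. These lie on counted edges at $v$, at most one per edge, or on bodies that contain $v$ and lack $j$. A body $B$ may also carry up to $3gh|T(B)|$ tokens of its own.

An edge has weight $1$ plus its number of tokens, so at most $2t+1$. Let $b(B)$ be $\beta$ minus the number of tokens on $B$, so that $b(B)\ge0.99\beta$. The *deficiency* of $S$ is
$$D(S)=h|V|+\sum_{B\in\mathcal B}\bigl(b(B)-h|B|\bigr)-\operatorname{wt}(E).$$
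A vertex in no body is *free*. The *nodes* are the bodies and the free vertices. Put $\nu(S)=\beta|\mathcal B|+h\cdot\#\{\text{free vertices}\}$, and call $S$ *large* if $\nu(S)\ge200\beta$. A *subsystem* keeps some vertices and some bodies and counted edges within them, with their marks and tokens.

A system is *thin* if any two bodies share fewer than $g$ vertices, no matching of $g$ counted edges joins two bodies, and every vertex has fewer than $g$ counted edges to each body. In a thin system, $R\subseteq V$ is *light* if:

- each vertex outside $R$ has at most $2g$ counted edges to $R$; and
- each body $B\not\subseteq R$ has $|B\cap R|\le\operatorname{cap}(B)$, and no matching of more than $2g$ counted edges joins $B\setminus R$ to $R$.

Taking maximal matchings shows that at most $2g^2$ counted edges join two bodies, and at most $8g^2$ join $B\setminus R$ to $R$.

A subsystem is *outer* if it has no body or counted edge inside $R$. For outer $S$, put $D_R(S)=D(S)-h|V(S)\cap R|$. When working relative to $R$, we do not count vertices of $R$ as free. This defines $\nu_R$ and relative largeness. A *port* of a body is one of its vertices that lies in $R$, lies in another body, or meets a counted edge. By default $R=\emptyset$.

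For $\gamma\in\{98\beta,100\beta\}$, a large outer system is *$\gamma$-critical* if $D_R\le\gamma+h/4$ and every proper large subsystem has $D_R>\gamma$.

**Definition.** A *frame* is a thin $100\beta$-critical system, with $R=\emptyset$, such that:

- $|A\cap B|<\tau(A,B)$ for any two bodies; and
- each color used as a mark is in the type of a body or marks at least $2\theta$ vertices.

Its type consists of all colors occurring in its marks or in the types of its bodies.

The *children* of a block are the blocks used in its last rule. For a frame, these are its bodies.

### 3.2 Counting Properties

**Lemma 5.** *Let $S$ be thin and outer for a light set $R$, with $\nu_R(S)\le10^7\beta$. Then $D_R(S)\ge0.8\,\nu_R(S)$. If $R=\emptyset$ and $S$ has one body $B$ and $a$ free vertices, then $D(S)\ge b(B)+0.8ha$.*

*Proof.* Let $a$ be the number of free vertices, and let $\mu(v)$ count the bodies containing $v$. Then
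$$D_R(S)=\sum_B b(B)+ha-\Lambda,\qquad \Lambda=h\sum_{v\notin R}(\mu(v)-1)^++h\sum_B|B\cap R|+\operatorname{wt}(E).\tag{1}$$
A free vertex meets at most $10^7(\theta+g)+2g$ counted edges, of total weight at most $0.2h$. Charge the rest of $\Lambda$ to the bodies. Each has at most $(10^7+1)g$ vertices that are shared or in $R$. It also has at most $(2\cdot10^7+8)g^2$ counted edges to other bodies or to $R$. So it is charged at most $0.1\beta$. ∎

The *load* of a free vertex is its weighted degree. The load of a body $B$ is $h|K_B|$ plus the weight of the counted edges at $B\setminus K_B$, where $K_B$ consists of its vertices in $R$ or in other bodies. The loads sum to at most $2\Lambda$.

**Lemma 6.** *Let $S$ be thin and $\gamma$-critical relative to a light set $R$.*

1. *We have $\nu_R(S)>10^7\beta$.*
2. *Each free vertex meets more than $h/(4t)$ counted edges.*
3. *If $K_B\subseteq K\subseteq B$, then $h|K|$ plus the weight of the counted edges at $B\setminus K$ is at least $0.98\beta$. In particular, $B$ has at least $0.98\theta$ ports.*
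4. *Every large subsystem has $D_R\ge\gamma-2\beta$.*

*Proof.* Lemma 5 gives (1), so removing a node leaves a large subsystem. Removing a free vertex shows that its weighted degree exceeds $3h/4$, which gives (2). Removing the body $B$ and the vertices of $B\setminus K$ gives (3).

For (4), only $S$ itself needs checking. If it has $N$ nodes, some node has load at most $2(\beta N-D_R(S))/N$. Removing that node gives $\gamma<(1-2/N)D_R(S)+2\beta$. ∎

By (2), the free vertices of a rank-$s$ frame are marked with all colors above $s$. So its type has level at most $s$. Induction on derivations now gives the following facts.

**Lemma 7.** *A block $B$ keeps its derivation if tags are added, or if tags with colors in $J(B)$ are erased. Its type contains the types of its children. It has more than $\operatorname{cap}(B)$ vertices, and each color in $T(B)$ tags at least $w_{\ell(B)}+t$ of them.*

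### 3.3 Merging

A *merge* replaces a subsystem by a block $Y$ on the same vertex set. We remove its bodies and all counted edges inside $Y$, and add $Y$ as a body. We then apply (R3) to every lacking color that marks $g$ vertices of $Y$. We use three merges.

- **(M1)** Apply (R1) to bodies $A,B$ that share $\tau(A,B)$ vertices or are joined by a matching of $g$ counted edges.
- **(M2)** Apply (R2) to a vertex with $g$ counted edges to a body.
- **(M3)** If neither applies, take a minimal large subsystem with $D\le100\beta$ and apply (R4).

For (M3), work in a copy of the subsystem. Erase each color that is in no body's type and marks fewer than $2\theta$ vertices, together with its tokens. These colors are at most $s$, and the deficiency rises by at most $20t^2g\theta\le h/4$. The copy is therefore a frame.

Each merge decreases $|\mathcal B|+|E|$. When none applies, the system is thin and has $D>0$, by Lemma 5 if it is not large.

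**Proposition 1.** *If $H$ is $8\beta_t$-connected, then $V(H)$ is a block.*

*Proof.* Start in rank $t$ with all edges counted and with no bodies, marks or tokens. Merge as long as possible. Every body has at least $200\theta$ vertices. Suppose none equals $V(H)$. We show that every node has load at least $2\beta$. By (1), this contradicts $D>0$.

The claim is clear for free vertices and for bodies with $2\theta$ shared vertices. Let $B$ be another body. Every edge leaving $B$ at an unshared vertex is counted. If $|B|\le4\beta$, one unshared vertex has $4\beta$ such edges. Otherwise, by connectivity, at least $4\beta$ vertices of $B$ have a neighbor outside $B$. ∎

An *opening merge* is any merge with the following properties. Its block has level at most $s$, and its type contains the types of the removed bodies. The replaced subsystem has $|\mathcal B|+|E|\ge2$, and has either $2\theta$ nodes, or a body and another node.

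**Lemma 8.** *Let $S$ be a thin large system of rank $s$ such that:*

1. *every large subsystem has $D\ge90\beta$;*
2. *every body has $\theta/2$ ports, and all but at most $g$ exceptional free vertices meet $h/(5t)$ counted edges;*
3. *$D(S)\le100\beta$.*

*Then some block of level at most $s$ in $V$ contains every body and every nonexceptional free vertex. Its type contains the types of all bodies, and contains only colors from these types or from marks.*

*If $D(S)\le100\beta+h/4$ and an opening merge is given, the same construction, started with that merge, still gives a block containing these nodes. Every frame it forms afterwards has rank $s$ and a smaller value of $|\mathcal B|+|E|$ than $S$.*

*Proof.* Merge as long as possible. For a current body $Y$, let $S_Y$ be the subsystem of $S$ on $Y$ consisting of the original bodies and edges absorbed into $Y$. The current deficiency is
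$$D(S)-\sum_Y\bigl(D(S_Y)-b(Y)\bigr).\tag{2}$$
If $S_Y$ is not large and has exactly one body, let $Y$ inherit that body's tokens. They become its own if the type grows. Otherwise give $Y$ no tokens.

Every summand in (2) is nonnegative, by hypothesis 1 and Lemma 5. Here we use that $|Y|\ge2\theta$ when $S_Y$ has no body. A body containing an opening merge contributes at least $0.8h$. So the final system has $D\le100\beta$, and hence is not large.

At most one final $S_Y$ is large, since two would make (2) negative. The original nodes not absorbed into such a $Y$, which we call *leftover*, comprise at most $4\cdot10^4$ bodies and $5\cdot10^4\theta$ free vertices. Lemma 5 gives $\nu(S)>10^7\beta$, so such a $Y$ exists.

By thinness, each nonexceptional leftover free vertex outside $Y$ has $g$ neighbors in $Y$. Add these vertices by (R2). A leftover body has at most $1.3\cdot 10^5g^2$ ports shared with or joined to other leftover bodies or exceptional vertices. Hence $\theta/4$ of its ports lie in the enlarged block or have a counted edge to it. This gives $\theta/(8g)\ge g$ disjoint links. Add these bodies by (R1). ∎

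## 4 Removing Vertices

Section 4.1 treats removals that supply lacking colors. Section 4.2 treats removals in a color that is already present.

### 4.1 Supplying Lacking Colors

A set $R\subsetneq B$ is *mild* for a block $B$ in two cases:

- $B$ is a frame and $R$ is light;
- $B$ is not a frame, and $\kappa(R,B_i)\le4^{m(B)}u_{\ell(B_i)}$ for each child $B_i$.

We associate a pair $(Y,J)$ with a mild set. If $B$ is not a frame, put $Y=B\setminus R$ and $J=J(B)$.

Suppose $B$ is given by a frame $S$. Let $S[R]$ consist of $R$ and the bodies and counted edges inside it. Let $W_0$ consist of the other bodies and counted edges, together with $V\setminus R$ and the vertices of $R$ that they use. Then $D_R(W_0)=D(S)-D(S[R])$. The system $W_0$ is large relative to $R$. Otherwise $S[R]$ would be large and proper, giving $D_R(W_0)<h/4$, contrary to Lemma 5.

The *core* $W$ is $W_0$ if $D(S[R])\le3\beta$. Otherwise it is a minimal large subsystem of $W_0$ with $D_R\le98\beta$. Put $Y=V(W)\setminus R$. Let $J$ be the set of colors that lie in the type of no body of $W$ and mark fewer than $g$ vertices of $Y$. Then $J(B)\subseteq J\subseteq[s]$.

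**Lemma 9.** *Let $R$ be mild for $B$, with $J\ne\emptyset$. For every $c:R\to J$, the set $Y$ is a block for $F^c$ that lacks only colors in $J$. In addition:*

- **Small case** *($B$ is not a frame, or $|R|<\theta/4$). We have $Y=B\setminus R$ and $J=J(B)$. Each vertex of $R$ has $w_{\ell(B)}$ neighbors in $Y$. If $R\ne\emptyset$, the type of $Y$ contains a color of $c(R)$.*
- **Large case** *(otherwise). For every set $L$ of at most $g$ vertices, $t$ disjoint edges join $R\setminus L$ to $Y$.*

Every $R\subseteq B$ with $|R|\le\operatorname{cap}(B)$ is mild and falls in the small case. The proof is by induction on derivations. It uses the following operation, which needs the lemma only for bodies.

**The operation $S-R$.** Let $S$ be thin and outer for a light set $R$. Color $R$ by $c$ so that every body containing $z\in R$ lacks $c(z)$. Delete $R$ and replace each body $B$ by the block $B\setminus R$. For each counted edge $zv$ with $z\in R$, mark $v$ with $c(z)$.

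Call $zv$ *paid* if $c(z)$ was not a mark of $v$, and $v$ either meets $12tg$ counted edges or lies in a body lacking $c(z)$. For each paid edge, the new mark places $\operatorname{wt}(zv)$ tokens on remaining edges at $v$, or on that body. Each body $B$ also receives $h|B\cap R|$ tokens. We may place further *bonus* tokens, up to doubling all these amounts. Finally, apply (R3) wherever a lacking color has $g$ marks in a body. A body that has gained a color takes all its tokens as its own.

The token limits hold. A new mark places at most $4g(2t+1)\le10tg$ tokens, every body meeting $R$ gains a color, and a body takes over at most $3gh$ tokens. Each free vertex loses at most $2g$ edges, and each body loses at most $9g^2$ ports. Moreover,
$$D(S-R)=D_R(S)+\text{unpaid weight}-\text{bonus},\qquad D(S')\ge D_R(S^+)-\text{bonus}.\tag{3}$$
Here $S'$ is any subsystem of $S-R$. The system $S^+$ arises from it by restoring $R$, the original versions of its bodies, and the counted edges from $V(S')$ to $R$.

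*Proof of Lemma 9.* Assume $R\ne\emptyset$. First let $B$ not be a frame. Induction applies to its children. A child that meets $R$ gains a color of $c(R)\subseteq J(B)$.

For (R1), at most $\min_i\kappa(R,B_i)\le4^{m(B)}u_{\min}$ of the disjoint links meet $R$. The new color lowers the threshold by more than this. For (R3), and for (R2) with $v\notin R$, at most $\operatorname{cap}(B_1)$ tags or neighbors are lost, and the same argument applies. For (R2) with $v\in R$, the vertex $v$ keeps $w_{\ell(B)}$ neighbors in $Y$. If $R=\{v\}$, then (R3) adds $c(v)$ to the type of $B_1$.

Now let $B$ be a frame. Erase the marks on $Y$ with colors in $J$. This raises deficiencies by at most $h/4$. Form $W-R$ without bonus. Every edge at $R$ is paid, by Lemma 6(2).

We check the hypotheses of Lemma 8. Hypothesis 2 follows from Lemma 6. If $W=W_0$, then $D(S[R])\ge0.8h$ gives hypothesis 3, and
$$D_R(S^+)=D(S^+\cup S[R])-D(S[R])\ge95\beta$$
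gives hypothesis 1. Otherwise $W$ is $98\beta$-critical and Lemma 6(4) applies. So $Y$ is a block, and (R3) supplies any remaining color outside $J$.

In the small case no body lies inside $R$, so $W=W_0$ and $J=J(B)$. The other claims follow by induction for vertices of $R$ in bodies, and from Lemma 6(2) and (R3) for free ones.

In the large case, $W$ uses at least $\theta/6$ vertices of $R$. This is clear if $W=S$. Otherwise $D(W)>100\beta$, so
$$h|V(W)\cap R|>100\beta-D_R(W).\tag{4}$$
The right side is at least $2\beta$ if $D(S[R])>3\beta$. Otherwise it is at least $D(S[R])-h/4\ge\beta/5-h/4$.

Discard $L$ from these vertices. If $t$ of the rest lie in bodies of $W$, each has $t$ neighbors in $Y$ by induction. Otherwise $\theta/8$ of them have counted edges to $Y$, and each vertex of $Y$ meets at most $2g$ of these edges. Both cases give the required matching. ∎

### 4.2 Removable Objects

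Let $S$ be a frame of rank $s\ge1$ on $V$. Let $X$ satisfy:

> $(*)$ Every body $B\not\subseteq X$ has $\kappa(X,B)<w_{\ell(B)}$, and every $v\in V\setminus X$ has fewer than $w_{\ell(v)}$ neighbors in $X$.

A body is *rich* if its type contains $s$. An *object* is a rich body not contained in $X$, or a vertex marked $s$ that lies neither in $X$ nor in a rich body. For an object $O$, let $Z(O)$ be the set of its vertices outside $X$ and outside all other rich bodies. These sets are disjoint.

Color $Z=Z(O)$ by $c\equiv s$. Call $O$ *removable* if $|O\setminus Z|\le w_s/4$ and there is a block $B'$ for $F^c$, of level at most $s$, such that:

- $V\setminus(Z\cup(X\cap O))\subseteq B'\subseteq V\setminus Z$;
- $T(B')$ contains $s$ and the types of all bodies other than $O$;
- $O$ has $t$ neighbors in $B'$ if it is a vertex, and $\kappa(O,B')\ge w_{s-1}$ if it is a body.

**Lemma 10.** *Let $n\ge1$ be the number of objects. If $n<100t$, every object is removable. Otherwise, a vertex object is removable, or more than $t$ objects are removable, or $S$ has an opening merge whose block is built by merges of rank $s-1$.*

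*Proof.* **A sufficient condition.** Suppose $|O\setminus Z|\le w_s/4$. If $O$ is a body, drop it from $\mathcal B$. The set $Z$ is now light: it misses the rich bodies, and meets any other body $B$ in fewer than $\tau(O,B)\le2w_s$ vertices (in at most one, if $O$ is a vertex). Delete $Z$ by the operation above. The resulting deficiency is
$$D(S)-\text{gain}+\text{unpaid weight}-\text{bonus}.$$
The gain is $h$ for a vertex and $b(O)-h|O\setminus Z|\ge0.98\beta$ for a body. We claim that $O$ is removable if
$$\text{bonus}\le\beta\quad\text{and}\quad\text{unpaid weight}-\text{bonus}\le\text{gain}-h/4.\tag{5}$$

Restoring $O$ to a large subsystem gives a large subsystem of $S$. So (3) gives a deficiency of at least $96\beta$. Lemma 8 therefore applies, with the newly free vertices of $X\cap O$ as exceptions. Let $B'$ be the resulting block.

A vertex object is free, with more than $h/(4t)$ neighbors, or lies in a body of level $s$. By Lemma 9, that body gains $s$ and keeps $w_s$ of its neighbors. A body object has $0.9\theta$ ports in $Z$. Each lies in a body of level $s$ or has a counted edge leaving $O$, and each outside vertex meets fewer than $g$ such edges. In every case we obtain the required links, and $s\in T(B')$ after (R3). This proves the claim.

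By $(*)$, at most $2g^2$ counted edges join $Z$ to $X$. Any other unpaid edge ends at a vertex marked $s$, or at a vertex of a rich body with fewer than $12tg$ counted edges. So it ends in an object. If $n<100t$, then $|O\setminus Z|\le w_{s-1}+100tg_{s-1}$ and the unpaid weight is at most $h/4$. Thus (5) holds.

**Many objects.** Let $n\ge100t$. A vertex object with $\ell(\varphi(v))>s$ has at most one counted edge and is removable, so assume there is none.

Let $E_1$ be the counted edges within the union of the objects. Choose a maximal $E_2\subseteq E_1$ in which every vertex with $\ell(\varphi(v))\ge s$ has degree at most one. Let $P$ be the set of such vertices that meet $E_2$. The objects and $E_2$ form a system of rank $s-1$, after dropping tokens and applying (R3) where needed. Use primes for its constants.

Merge in this system. The first merge that uses an original body, or creates a block with $2\theta$ vertices, gives an opening merge for $S$. Suppose there is none. Then every new body $Y$ has $200\theta'\le|Y|<2\theta$. It also avoids $P$, since its vertices have degree at least two in $E_2$.

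Let $\xi=\sum_v(\mu(v)-1)^+$, counting only body objects, and let $E_3$ be the surviving edges. The final deficiency is positive, so
$$h'\xi+\sum_{Y\text{ new}}(h'|Y|-\beta')+|E_3|<\beta'n.$$
It follows that $\xi\le\theta'n$, $|P|\le2\beta'n$, $\sum|Y|\le2\theta'n$ and $|E_2|\le(\beta'+2\theta\theta')n$.

Call an edge of $E_1$ *minor* if it is in $E_2$, or meets a vertex of $P$ that has fewer than $12tg$ counted edges. There are at most $\theta^2n$ minor edges.

An unpaid edge $zv$, with $z\in Z(O)$ and $v\notin X$, is *major for $O$* if it is not minor. By maximality of $E_2$, it has an end in $P$. That end has at least $12tg$ counted edges, so it is not marked $s$. As the edge is unpaid, that end is $z$. Hence an edge is major for at most one object, and never for a vertex object.

The subsystem of $S$ formed by the objects and $E_1$ has positive deficiency, so $\operatorname{wt}(E_1)\le\beta n$. By Markov's inequality, at least $0.19n>t$ objects $O$ have all the following properties:

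- $O$ shares at most $100\theta'$ vertices with other objects;
- $|P\cap Z(O)|\le100\beta'$;
- at most $100\theta^2$ minor edges meet $Z(O)$;
- its major edges have total weight at most $4\beta/3$.

Such an object has $|O\setminus Z|\le w_s/4$, and its minor edges and edges to $X$ weigh at most $h/4$. For a vertex, this gives (5).

For a body, apply Lemma 6(3) with $K=K_O\cup(O\setminus Z)\cup(P\cap Z)$. No edge at $O\setminus K$ is major. So the deletion places at least $0.9\beta$ tokens before any bonus. We may take a bonus of $\beta/2$, and (5) follows. ∎

## 5 Solving Blocks

A block $U$ has *terminals outside $X$* if there are distinct vertices $z_j\in U\setminus X$, for $j\in J(U)$, with $j\in F(z_j)$. Complete blocks satisfy this vacuously.

**Proposition 2.** *Let $U$ be a block and $X$ a vertex set.*

- **(A)** *If $U$ has terminals outside $X$, it is solvable over $X$.*
- **(B)** *If $U$ is deficient and $\kappa(X,U)\ge w_{\ell(U)}$, it is solvable over $X$. Suppose also that $U$ lacks a color other than $s$, that $X$ is part of an $s$-layered placement not containing any vertex of $U\setminus X$, and that at most $w_s/2$ vertices of $X$ are low. Then the solution can refine this placement, with all of $U\setminus X$ high.*

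Theorem 1 follows at once. By Proposition 1, $V(G-r)$ is a block. The tagging of Lemma 1 gives it terminals, so (A) and Lemma 1 give the trees.

We prove Proposition 2 for all taggings, by lexicographic induction on $(|U\setminus X|,\ |U|,\ \mathbf 1_{X\neq\emptyset})$. For each value we prove (B) first, by a further induction on the length of the derivation. We may assume $U\not\subseteq X$. Solving a nonempty subset of $U\setminus X$ suffices in (B), and in (A) for complete $U$, because we can add it to $X$ and continue. We call this *progress*.

### 5.1 Proof of (B)

If some $v\in U\setminus X$ has $w_{\ell(v)}$ neighbors in $X$, place it by Lemma 3. In the layered case, if $s\notin F(v)$, then $\ell(v)\ge s$, so $t$ of these neighbors are high. If a child $B_i\not\subseteq X$ has $\kappa(X,B_i)\ge w_{\ell(B_i)}$, solve it by induction. Assume neither applies.

Then $R=X\cap U$ is mild. For a frame this is immediate. For the other rules, no child lies in $X$, since the other child or the added vertex would then have qualified above.

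Take $(Y,J)$ from Lemma 9. There are $t$ disjoint edges between $X$ and $Y$. In the small case they come from the links between $X$ and $U$, since each vertex of $R$ has many neighbors in $Y$. If the placement is layered and $s\in J$, we can choose their ends in $X$ high. Indeed, the small case has at least $w_s$ links. In the large case the rank is at least $s$, so the low vertices can be excluded.

Lemma 3 gives a point $p$ and a coloring $c:X\to J$ that takes every value on these ends. In the layered case $p$ is high, as $J\ne\{s\}$. For $F^c$, the set $Y$ is a block with terminals. Solve it over $\emptyset$ by (A) and insert it at $p$. Every added tag is now supplied by a neighbor in $X$, so this is progress. ∎

### 5.2 Reductions for (A)

Suppose $U$ lacks $j$. Apply Lemma 9 with $R=\{z_j\}$ and $c(z_j)=j$. The block $U-z_j$ has $j$ in its type and keeps the other terminals. Solve it by induction. Then place $z_j$ by Lemma 3(1), with $s=j$ and $J=[t]\setminus\{j\}$.

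Now let $U$ be complete. Call a block *ready* if it satisfies the hypothesis of (A) or (B). Call a vertex ready if it has level $0$ or has $w_{\ell(v)}$ neighbors in $X$. By what is already proved, we may assume:

> **(N)** No vertex of $U\setminus X$ is ready. No block $B\subsetneq U$ with $B\not\subseteq X$ is ready. No deficient block with vertex set $U$ is ready.

By Lemma 7, in a block that is not ready, each color of its type tags $t$ vertices outside $X$. If every color tags $t$ vertices of $U\setminus X$, then every block on $U$ has terminals, and so is complete by (N).

A complete block on $U$ cannot end with (R2): its child would lie in $X$, and the added vertex would be ready. It cannot end with (R3) either, since its child would have a terminal.

Suppose a shortest derivation ends with (R1). Neither child lies in $X$, since the other would be ready. So neither is ready, every block on $U$ is complete, and both children are proper subsets. Thus $U$ is a union of two proper blocks by (R1), or a frame. Both cases use the following claim.

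**Claim.** *Let $O\subsetneq U$ be a block with $O\not\subseteq X$. Let $Y\subseteq U\setminus(O\cup X)$ and $\emptyset\ne I\subseteq T(O)$. Suppose $t$ disjoint edges join $O\setminus X$ to $Y$. Suppose also that, for every $c:O\cup X\to I$, the set $Y$ is a block for $F^c$ lacking only colors in $I$. Then we can make progress.*

*Proof.* By (N), $O$ is deficient and $|O\cap X|\le\operatorname{cap}(O)$. Erase the tags on $O$ with colors in $J(O)$. If $O\cap X\ne\emptyset$, choose $j_0\in J(O)$, remove $O\cap X$ in color $j_0$ by Lemma 9, and put $J=J(O)\setminus\{j_0\}$. Otherwise put $J=J(O)$.

Add terminals for $J$ at the ends of $|J|$ of the given edges, and solve $O\setminus X$ over $\emptyset$ by induction. Lemma 2 gives $c:O\setminus X\to I$ taking every value on the ends of the given edges. Set $c=i_0$ on $X$, for some $i_0\in I$. Then $Y$ has terminals for $F^c$, so we can solve it over $\emptyset$.

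Apply Lemma 2 in $Y$, designating the partners of the terminals of $O$, to obtain $d:Y\to J$. Each color in $J$ tags exactly one vertex of $O\setminus X$. We may therefore permute the coordinates in $J$ there, so that each terminal has the color $d$ of its partner. This does not change $c$. Lemma 4 now supplies every added tag by an actual neighbor. ∎

### 5.3 Unions of Two Blocks

Suppose (R1) gives a complete block on $U$ from two proper subsets. As above, neither is ready and every block on $U$ is complete. The two levels differ, since both are positive and the union is complete.

Among such pairs $(A,B)$ with $\ell(A)<\ell(B)$, maximize $|A|$, then maximize $|T(A)|$, and then minimize the length of the derivation of $B$. We have $J(B)\subseteq T(A)$, and the choice has three consequences.

1. No deficient block $A'$ has $A\subsetneq A'\subseteq U$ and $T(A')\supseteq T(A)$. In particular, no $v\in U\setminus A$ has $\tau(A,v)$ neighbors in $A$.
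2. A child $B_i$ of $B$ with $\kappa(A,B_i)\ge\tau(A,B_i)$ has $B_i\subseteq A$ and $T(B_i)\subseteq T(A)$. Otherwise $(A\cup B_i,B)$ or $(A,B_i)$ would be a better pair.
3. Every color that tags $g_{\ell(A)}$ vertices of $A$ lies in $T(A)$.

Put $R=(A\cup X)\cap B$. Every child $B_i\not\subseteq A$ satisfies
$$\kappa(R,B_i)\le\kappa(A,B_i)+\kappa(X,B)\le3w_{\ell(B_i)}=u_{\ell(B_i)}.$$
We show that $R$ is mild and that its pair $(Y,J)$ has $J\subseteq T(A)$.

If $B$ is not a frame, no child lies in $A$. For (R3) this is clear. For (R1) and (R2) it follows from consequences 2 and 1, because $\ell(A)<\ell(B)$ gives $\tau(A,B_2)\le\tau(B_1,B_2)$ and $\tau(A,v)\le\tau(B_1,v)$. So $R$ is mild and $J=J(B)\subseteq T(A)$.

Suppose $B$ is a frame $S$. Then $R$ is light, by the displayed bound, consequence 1 and (N). A color lies in $T(A)$ if it is in the type of a body inside $R$, or marks $2g$ vertices of $R$. Since $A$ is deficient, $R\ne B$. The same observation gives $J\subseteq T(A)$ when $D(S[R])\le3\beta$.

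Otherwise the core $W$ is $98\beta$-critical. Suppose $j\in J\setminus T(A)$. Add $A$ to $W$ as a body without tokens, leaving new vertices unmarked. Erase the fewer than $3g$ marks of color $j$. The resulting system is thin, and we check that Lemma 8 applies to it.

- Its deficiency is at most $98\beta+\beta+gh+h/4\le100\beta$.
- By (4), $A$ has $2\theta-g$ ports. Lemma 6 handles the nodes of $W$. The vertices of $R\setminus A$ are the exceptions.
- Let $S'$ be a subsystem and $S''$ its part in $W$. For some $e\ge0$, we have $D(S')\ge D_R(S'')+e$ and $\nu(S')\le\nu_R(S'')+e$. Since $D_R(S'')\ge\min(96\beta,\ 0.8\nu_R(S''))$, a large $S'$ has $D(S')\ge90\beta$.

Lemma 8 gives a block that contains $A\cup Y$ and lacks $j$, contrary to consequence 1. Hence $J\subseteq T(A)$.

Finally, $t$ disjoint edges join $A\setminus X$ to $Y$. In the large case, take $L=X\cap B$. In the small case, $A$ and $B$ have $w_{\ell(B)}$ disjoint links, and fewer than $w_{\ell(A)}$ of them meet $X$. Each remaining link is a suitable edge, or a vertex with many neighbors in $Y$. The Claim applies with $O=A$ and $I=J$.

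### 5.4 Frames

Assume Section 5.3 does not apply. Choose a complete frame $S$ on $U$, minimizing first its rank $s$ and then $|\mathcal B|+|E|$. By (N), we have $s\ge1$ and $(*)$ holds.

Every block on $U$ of level at most $s$ is ready, and hence complete. This is immediate if $|X\cap U|\ge w_s$. Otherwise no body lies in $X$, and every color tags $t$ vertices of $U\setminus X$.

It follows that the opening merge of Lemma 10 does not exist. If it did, Lemma 8 would construct a block on $U$. The first such block would arise from (R1) with proper children, from (R2), or from a frame that contradicts the choice of $S$.

If there are no objects, all rich bodies and all vertices marked $s$ lie in $X$. Then $R=X\cap U$ falls in the large case of Lemma 9, with $s\in J$. We make progress as in Section 5.1. So assume there is an object.

Call a body object $O$ *essential* if some color $j\ne s$ is in no other body's type and marks fewer than $g$ vertices outside $O$. Since the frame is complete, this forces $j\in T(O)$. So at most $t$ objects are essential.

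**Case 1: some object $O$ is removable, and either it is not essential or $|X\cap U|\ge2w_s$.** The block $B'$ is complete after (R3), or it contains $w_s$ vertices of $X$. Solve it over $X$ for $F^c$ by induction, and make all placed vertices low.

If $O$ is a vertex, place it by Lemma 3(1). Otherwise let $X_0$ consist of $O\setminus Z(O)$ and the placed ends of $w_{s-1}$ disjoint links between $B'$ and $O$. Then $|X_0|\le w_s/2$, and $O$ lacks a color other than $s$. By (B), we can solve $O$ over $X_0$ with $Z(O)$ high. In both cases, the tags added to $B'$ are supplied by neighbors in $Z(O)$, so $U$ is solved.

**Case 2: otherwise.** By Lemma 10, every object is essential and $|X\cap U|<2w_s$. In particular, no body lies in $X$. Let $O$ be an object of minimum level, and let $j$ witness that it is essential. Put $R=O\cup(X\cap U)$.

Every other body $B$ lacks $j$ and has $\ell(B)\ge\ell(O)$. Therefore
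$$|R\cap B|\le\tau(O,B)+w_{\ell(B)}\le2w_{\ell(B)}+\tfrac12\operatorname{cap}(B)\le\operatorname{cap}(B).$$
By thinness, $R$ is light. Also $D(S[R])\le3\beta$, so $R\ne U$ and the core is $W_0$.

Its color set $J$ contains $j$. A color outside $T(O)$ is in another body's type or marks $\theta$ vertices outside $R$, so $J\subseteq T(O)$. The large case of Lemma 9, with $L=X\cap U$, gives $t$ disjoint edges between $O\setminus X$ and $Y$. The Claim applies with $I=J$.

This proves Proposition 2, and with it Theorem 1. ∎

## 6 Conclusion

We showed that the number of independent spanning trees grows without bound with the connectivity alone. Two questions remain. First, can $f(t)$ be polynomial, or linear? Our doubly exponential bound comes from using a new scale for each color. Second, does the qualitative statement hold for digraphs? Our counting lets an edge serve either of its ends, so it does not apply there.

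## Appendix A: Assignments in Ordered Groups

We use a standard consequence of Hölder's theorem (see [CR16]): *every nontrivial finitely generated group with a total order invariant on both sides has a nonzero, weakly order-preserving homomorphism to $\mathbb R$.*

*Proof of Lemma 2.* Consider a bipartite graph that has a perfect matching and has edge labels in $\Gamma$. A *rescaling* multiplies all labels at each left vertex on the left, and all labels at each right vertex on the right, by chosen group elements. We claim that some rescaling makes every label at most $1$, with equality on a perfect matching.

Induct on the number of edges. Rescale so that a maximal spanning forest has all labels $1$. If every label is now $1$, we are done. Otherwise, let $\chi$ be a homomorphism as above on the group generated by the labels.

Real assignment duality gives a rescaling after which $\chi\le0$ on all edges, and the edges with $\chi=0$ contain a perfect matching. The required potentials are shortest-path sums of signed edge values, so they lie in the image of $\chi$. Some edge has $\chi<0$. Otherwise the forest would force the potentials to cancel on each component, and $\chi$ would vanish on all generators. Apply induction within $\ker\chi$ to the edges with $\chi=0$. The other labels stay below $1$, which proves the claim.

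Apply the claim to the labels $x_j(y)$, for designated $y$ and $j\in J$. It gives $p$ such that the graph joining each designated $y$ to its maximizing colors has a perfect matching.

Now append generic real coordinates to all placed vertices. With these as weights, that graph has a unique maximum perfect matching. So a nonempty open set of real potentials makes each designated vertex strictly prefer its matched color. Append to $p$ a point of this set that creates no tie at any placed vertex. ∎
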